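# Minimax Quantizer Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimax excess risk of a $k$-point quantizer, or $k$-means codebook, learned from $n$ observations in the unit ball of $\mathbb R^d$. Bartlett, Linder and Lugosi (1998) conjectured that it has the form $d^{a-1}\sqrt{k^{1-b/d}/n}$ for some $a\in[1,3/2]$ and $b\in[2,4]$. We identify both exponents. Treating the number of code points as an $\ell_0$ norm, we derive an exponential inequality for the excess risk at the scale $\sqrt{dk^{1-4/d}/n}$. This gives $b=4$ and the exact minimax rate in every fixed dimension. We then solve the $\ell_0$-penalized problem exactly for distributions built from algebraic-geometry codes. The resulting lower bound gives $a=3/2$, up to a factor $\sqrt{\ln d}$. It also shows that no estimator attains the dimension-free rate $\sqrt{k/n}$.

## 1 Introduction

The statistical theory of $k$-means clustering, or empirical quantizer design, goes back to Pollard (1981). Graf and Luschgy (2000) give a book-length account of quantization, and Linder (2002) surveys the learning problem. Let $X$ have an unknown distribution $P$ on the closed unit ball $\mathbb B$ of $\mathbb R^d$. A codebook $\theta$ is a nonempty finite subset of $\mathbb B$, and $\|\theta\|_0$ is its cardinality. Its loss and risk are
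$$\rho(x,\theta)\equiv\min_{c\in\theta}\|x-c\|^2,\qquad S(\theta)\equiv\mathbb E[\rho(X,\theta)].$$
Write $S_k^*\equiv\min_{\|\theta\|_0\le k}S(\theta)$. Our subject is the minimax excess risk
$$\mathcal R(n,k,d)\equiv\inf_{\widehat\theta}\sup_P\mathbb E\big[S(\widehat\theta)-S_k^*\big],\tag{1.1}$$
where $\widehat\theta$ ranges over estimators that use $n$ independent observations and return at most $k$ points. Throughout, $c$ and $C$ denote positive universal constants.

Bartlett, Linder and Lugosi (1998) proved that, for $k\ge3$ and large $n$,
$$c\sqrt{\frac{k^{1-4/d}}{n}}\le\mathcal R(n,k,d)\le C\sqrt{\frac{d\,k^{1-2/d}\ln n}{n}}.\tag{1.2}$$
The two sides differ by a power of $k$ in every dimension, and by a full factor of $k$ for scalar quantizers. Working in a ball of radius $\sqrt d$, which multiplies (1.1) by $d$, they conjectured the order $d^a\sqrt{k^{1-b/d}/n}$ for some $a\in[1,3/2]$ and $b\in[2,4]$. Antos (2005) improved the constant in the lower bound. To our knowledge, neither exponent has been determined.

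Later work has concentrated on bounds that are free of $d$. Biau, Devroye and Lugosi (2008) obtained $k/\sqrt n$. Fefferman, Mitter and Narayanan (2016) and Appert and Catoni (2021) reached $\sqrt{k/n}$ up to logarithmic factors. The best such bound known to us is $\sqrt{k\ln k/n}$, due to Cohen-Addad, Lattanzi and Schwiegelshohn (2025). The benchmark in this literature is the lower bound $\sqrt{k/n}$ from (1.2), which leaves open whether any logarithm is needed.

We approach these questions through $\ell_0$-penalization. Our starting point is the analysis of sparse quantile regression by Chen and Lee (2023), which builds on Bousquet (2002) and Massart and Nédélec (2006). They charge a price $\lambda$ for each active parameter, of the order of the risk per parameter. They then combine the resulting basic inequality with concentration for a localized empirical process of Lipschitz losses. For quantizers the corresponding price is $\lambda\asymp k^{-1-2/d}$ per code point. Their localization uses a margin condition, which a minimax analysis of (1.1) cannot assume. Here the basic inequality itself supplies the localization: a region far from the codebook must have little mass, since otherwise it would pay to add a point there.

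We make two contributions. The first is an exponential inequality at the scale $\sqrt{dk^{1-4/d}/n}$, valid for every distribution on $\mathbb B$. It shows that the left side of (1.2) is the exact rate in each fixed dimension. Its deterministic ingredients have precedents in the micro–macro inequalities of Graf, Luschgy and Pagès (2008) and the local radii of Mettu and Plaxton (2003).

The second is a lower bound that improves the left side of (1.2) by the factor $\sqrt{D/\ln(2D)}$, where $D=\min\{d,\ln k\}$. We construct a distribution whose $\ell_0$-penalized problem can be solved exactly and has very many dissimilar solutions. Pricing centers in this way is familiar from Jain and Vazirani (2001), and the combinatorial effect we exploit resembles the one behind the $k\ln k$ lower bound of Eisenstat and Angluin (2007) for $k$-fold unions. The construction uses the codes of Ashikhmin, Barg and Vlăduţ (2001), the rank structure of interleaved codes (see Gopalan, Guruswami and Raghavendra, 2011), and the nibble method of Rödl (1985).

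Section 2 defines the estimator. Section 3 states the upper and lower bounds, and Section 4 concludes. All proofs are in Appendix A.

## 2 An $\ell_0$-Based Approach to Quantizer Design

Let $P_n$ be the empirical distribution and $S_n(\theta)\equiv P_n\rho(\cdot,\theta)$. A $t$-net is a subset of $\mathbb B$ that comes within distance $t$ of every point of $\mathbb B$. By the usual volume bound, for each integer $m\ge1$,
$$\mathbb B\text{ has a }3m^{-1/d}\text{-net with }m\text{ points}.\tag{2.1}$$
For a finite set $A\subset\mathbb B$, let $\Theta(A)$ be the class of codebooks that contain $A$ and have at most $k$ points. Let $\widehat\theta$ be a measurable solution of
$$\min_{\theta\in\Theta(A)}S_n(\theta).\tag{2.2}$$
The choice $A=\emptyset$ gives the ordinary $k$-means estimator. For $n\ge4kd$, put
$$r\equiv k^{-1/d},\qquad\varepsilon\equiv\sqrt{kd/n}\le1/2.$$
The *anchored* estimator takes $A$ to be the net (2.1) with $\lfloor\varepsilon k\rfloor$ points, or the empty set if $\varepsilon k<1$. The anchors protect regions that the sample has missed.

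Constrained and penalized problems need not agree when the objective is non-convex. Lemma 1 shows, however, that if $|A|\le k/2$, every solution of (2.2) also solves the $\ell_0$-penalized problem
$$\min_{\theta\supset A}\ S_n(\theta)+\lambda(\|\theta\|_0-k)_+,\qquad\lambda\equiv72^2\,k^{-1-2/d}.\tag{2.3}$$
We may therefore compare $\widehat\theta$ with larger codebooks, at the price $\lambda$ per extra point. We study only statistical performance and make no claim about the cost of computing $\widehat\theta$.

## 3 Theory for $\ell_0$-Based Quantizer Design

### 3.1 Assumptions

**Assumption 1.** The observations $X_1,\dots,X_n$ are independent with common distribution $P$, and $P(\mathbb B)=1$.

No density, separation or uniqueness condition is imposed. Margin conditions give faster rates for particular distributions (Levrard, 2015), but they exclude the distributions that determine (1.1).

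### 3.2 Non-Asymptotic Bounds and Minimax Optimal Rates

Our upper bounds follow from an exponential inequality.

**Theorem 1.** *Let Assumption 1 hold and $n\ge4kd$. For every $y\ge1$, the anchored estimator satisfies*
$$\mathbb P\left[S(\widehat\theta)-S_k^*>Cy\sqrt{\frac{d\,k^{1-4/d}}{n}}\right]\le\exp(-y).\tag{3.1}$$
*If $d\ge3$, the ordinary $k$-means estimator satisfies the same inequality.*

Integrating (3.1) gives the minimax rate in fixed dimension.

**Corollary 1.** *For all $n,d\ge1$ and $k\ge3$,*
$$c\,k^{-2/d}\min\Big\{1,\sqrt{k/n}\Big\}\le\mathcal R(n,k,d)\le C\,k^{-2/d}\min\Big\{1,\sqrt{kd/n}\Big\}.\tag{3.2}$$
*In particular, for each fixed $d$, $\mathcal R(n,k,d)\asymp\sqrt{k^{1-4/d}/n}$ uniformly over $n\ge k\ge3$.*

The lower bound in (3.2) is that of Bartlett, Linder and Lugosi (1998). The upper bound improves theirs by the factor $k^{1/d}\sqrt{\ln n}$.

**Remark 1.** The ordinary estimator is not minimax optimal when $d=1$. Let $P$ put mass $1/n$ at $1$ and spread the rest uniformly on $[-1,0]$, with $n>k\ge2$. With probability at least $1/4$ the sample misses the atom. All code points then lie in $[-1,0]$, and the excess risk is at least $1/n-C/k^3$. This is much larger than $(k^3n)^{-1/2}$ when $n\ll k^3$.

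### 3.3 Dependence on the Dimension

The next theorem shows that the factor $\sqrt d$ in (3.1) is nearly unimprovable.

**Theorem 2.** *Let $n,d\ge1$, $k\ge3$ and $D\equiv\min\{d,\ln k\}$. Then*
$$\mathcal R(n,k,d)\ge c\,k^{-2/d}\min\left\{1,\sqrt{\frac{kD}{n\ln(2D)}}\right\}.\tag{3.3}$$

We record its consequences in the two regimes.

**Corollary 2.** *Let $k\ge3$.*

*(i) If $d\le\ln k$ and $n\ge kd$, then*
$$c\sqrt{\frac{d\,k^{1-4/d}}{n\ln(2d)}}\le\mathcal R(n,k,d)\le C\sqrt{\frac{d\,k^{1-4/d}}{n}}.$$

*(ii) If $d\ge\ln k$ and $n\ge k\ln k$, then*
$$\mathcal R(n,k,d)\ge c\sqrt{\frac{k\ln k}{n\ln(2\ln k)}}.$$

Part (i) gives the conjectured form with $a=3/2$ and $b=4$, up to the factor $\sqrt{\ln(2d)}$. Part (ii) rules out the dimension-free rate $\sqrt{k/n}$ for every estimator. It also shows that the power of $\ln k$ in the bound of Cohen-Addad, Lattanzi and Schwiegelshohn (2025) cannot be lowered.

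**Remark 2.** We have not removed the factor $\sqrt{\ln(2D)}$ from (3.3), and we do not know whether it belongs in the true rate. The constant $c$ that our proof gives is extremely small.

## 4 Conclusions

Pricing code points by an $\ell_0$ penalty gives both sides of the minimax problem. For the upper bound, the price limits the mass that can lie far from an optimal codebook, which yields the exact rate in every fixed dimension. For the lower bound, it certifies that many codebooks are exactly optimal, which determines the exponent of the dimension. The remaining question is the factor $\sqrt{\ln(2D)}$.

## Appendix A: Proofs

### A.1 Lemmas

The first two lemmas are used for Theorem 1.

**Lemma 1 (Basic inequality).** *Let $\mu$ be a probability measure on $\mathbb B$, let $|A|\le k/2$, and let $\theta_\mu$ minimize $S_\mu(\theta)\equiv\mu\rho(\cdot,\theta)$ over $\Theta(A)$. For every codebook $\theta\supset A$,*
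$$S_\mu(\theta_\mu)\le S_\mu(\theta)+\lambda(\|\theta\|_0-k)_+.\tag{A.1}$$
*If a Borel set $I\subset\mathbb B$ of diameter at most $t$ contains a point $x$ with $\rho(x,\theta_\mu)>9t^2$, then $\mu(I)\le\lambda/(3t^2)$.*

*Proof.* Suppose $\|\theta\|_0>k$, and let $m=|\theta\setminus A|$, so that $m\ge\max\{2,k/2\}$. Fix a Voronoi partition for $\theta$. Move each point of $\theta\setminus A$ to the centroid of its cell, leaving it in place if the cell is null. This does not increase the cost of the partition.

More than $m/2$ of these $m$ cells have mass at most $2/m$. Apply (2.1) with $\lfloor m/2\rfloor\ge m/3$ points. Two of these cells then have centroids within distance $18m^{-1/d}$. Serving both cells from one of the two centroids raises the cost by at most
$$(2/m)\cdot18^2m^{-2/d}\le\lambda.$$
The new codebook contains $A$ and has fewer points. Iteration proves (A.1).

For the last claim, every point of $I$ is farther than $2t$ from $\theta_\mu$ and within $t$ of $x$. Adding $x$ to $\theta_\mu$ therefore lowers the risk by at least $3t^2\mu(I)$. By (A.1), this is at most $\lambda$. ∎

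**Lemma 2 (Bousquet, 2002).** *Let $\mathcal G$ be a class of measurable functions, separable in the supremum norm, with $0\le g\le b$ and $Pg^2\le v$ for all $g\in\mathcal G$. Put $Z=\sup_{g\in\mathcal G}|(P_n-P)g|$. For every $y>0$,*
$$\mathbb P\Big[Z>2\mathbb EZ+C\sqrt{vy/n}+Cby/n\Big]\le e^{-y}.$$

The remaining lemmas are used for Theorem 2. For a vector $v$ over a finite field, $|v|$ is its weight, the number of nonzero coordinates.

**Lemma 3 (A code with many minimal words).** *There are a power of two $q$, a constant $\gamma\in(0,1/6)$ and an increasing geometric progression of integers $N$ with the following property. For each $N$, $w\equiv2^{-64}N$ is an integer and there is a linear code $\mathcal C\subset\mathbb F_q^N$ such that:*

*(a) every nonzero word has weight at least $w$;*

*(b) at least $2^w$ pairwise non-proportional words have weight exactly $w$;*

*(c) if $v,v'$ are linearly independent words of weight at most $(1+\gamma)w$, then $|\operatorname{supp}v\cup\operatorname{supp}v'|>7w/4$.*

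*Proof.* We first follow Ashikhmin, Barg and Vlăduţ (2001). For $q=\ell^2$ and each $i\ge1$, Garcia and Stichtenoth (1996) construct a function field over $\mathbb F_q$ with genus $g\le\ell^i$ and at least $N=(\ell-1)\ell^i$ rational places. Fix $N$ of these places. By Weil's theorem, there are at most $(1+\ell)^{2g}$ divisor classes of each degree. Fix a power of two $\ell\ge2^{66}$ so large that this number is at most $2^w$. Put $\gamma=1/(2\log_2q)$, and keep only large $i$.

Each set of $w$ places defines a divisor of degree $N-w$, the sum of the other $N-w$ places. At least $\binom Nw2^{-w}\ge2^{63w}$ of these divisors lie in one class. By weak approximation, this class has a representative $G$ whose support avoids the $N$ places. Let $\mathcal C_0$ consist of the evaluations of the Riemann–Roch space $L(G)$ at the $N$ places. A nonzero function in $L(G)$ vanishes at no more than $N-w$ of them, so $\mathcal C_0$ satisfies (a). Each of the $2^{63w}$ sets is the support of a word of $\mathcal C_0$.

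By the Singleton bound, a set of at most $(1+\gamma)w$ coordinates supports at most $q^{\gamma w+1}\le2^w$ words. The number of pairs in $\mathcal C_0$ that violate (c) is therefore at most
$$\binom N{7w/4}\,4^{7w/4}\,2^{2w}\le2^{120w}.$$

Let $\mathcal C$ be the subcode cut out by independent uniformly random homogeneous linear equations. Choose their number so that each nonzero word survives with probability $\pi\in(2^{-61w}/q,\,2^{-61w}]$. Two linearly independent words survive independently. The expected number of surviving pairs that violate (c) is thus at most $2^{-2w}$. Taking one word for each of the $2^{63w}$ supports, the expected number of survivors is at least $2^{2w}/q$. Markov's and Chebyshev's inequalities show that (b) and (c) hold together with positive probability. ∎

We now fix notation for the lower bound. From here on, $N$ exceeds a sufficiently large universal constant. Put
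$$\eta\equiv\gamma/16,\qquad p\equiv\eta/(4e^2).$$
Let $M$ be the largest power of $q$ not exceeding $w/(2\log_2(18/p))$, so that $M\asymp N$. The price of a code point in the lower bound will be $\lambda_0\equiv\eta M$.

Let $\mathbb F$ be the field with $M$ elements, and let $\mathcal X\subset\mathbb F^N$ be the $\mathbb F$-span of $\mathcal C$. Call $z\in\mathcal X$ *short* if $0<|z|\le(1+\gamma)w$. A *line* is a set $x+\mathbb Fz$ with $x\in\mathcal X$ and $z$ short. It has $M$ points, and it is *minimal* if $|z|=w$. We use three facts.

- **(F1)** Every nonzero $z\in\mathcal X$ has $|z|\ge w$, and $2^w\le|\mathcal X|\le M^N$.
- **(F2)** Distinct lines share at most one point. Every point lies on the same number of minimal lines, and this number is at least $2^w$.
- **(F3)** Three points with pairwise short differences lie on one line.

To verify them, expand $z=\sum_iu_iv_i$, where $(u_i)$ is a basis of $\mathbb F$ over $\mathbb F_q$ and $v_i\in\mathcal C$. The support of $z$ is the union of the supports of the $v_i$. Facts (F1) and (F2) now follow from (a) and (b). If $z$ is short, (c) forces the $v_i$ to be proportional, so $z$ is a multiple of a single short word of $\mathcal C$. Finally, suppose $z$, $z'$ and $z-z'$ are short. Each coordinate in $\operatorname{supp}z\cup\operatorname{supp}z'$ belongs to at least two of the three supports. This union therefore has size at most $\frac32(1+\gamma)w\le7w/4$, and (c) gives $z'\in\mathbb Fz$. This proves (F3).

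**Lemma 4 (Euclidean embedding).** *There is a map $\phi:\mathcal X\to\mathbb R^{d_1}$, with $d_1\le CN\ln N$ and $\|\phi(x)\|\le C$, such that $\kappa(x,x')\equiv1-\frac12\|\phi(x)-\phi(x')\|^2$ satisfies $\kappa(x,x')\le2\eta$ for $x\ne x'$ and*
$$\sum_{x,x'\in V}\kappa(x,x')\le\lambda_0|V|\quad\text{for every }V\subset\mathcal X.\tag{A.2}$$
*Equality holds in (A.2) when $V$ is a minimal line.*

*Proof.* There is an $\mathbb F_2$-linear map $E:\mathbb F\to\{0,1\}^m$, with $m\le C\ln M$ and no identically zero coordinate, such that $|E(u)|\in(1\pm\eta/8)m/2$ for all $u\ne0$. To obtain it, choose the coordinates as independent uniform nonzero functionals, and apply Hoeffding's inequality and a union bound. Regard $\{0,1\}^m$ as a subset of $\mathbb R^m$ and set
$$\phi(x)=\sqrt{\frac{4(1-\eta)}{wm}}\,\big(E(x_1),\dots,E(x_N)\big).$$
Then $\|\phi(x)\|^2\le4N/w$, and
$$1-\kappa(x,x')\in(1\pm\eta/8)(1-\eta)\,|x-x'|/w.$$
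Hence, for $x\ne x'$, we have $\kappa(x,x')\le2\eta$, and $\kappa(x,x')\le-8\eta$ unless $x-x'$ is short.

Consider first a line with direction $z$, and put $\bar\kappa=1-(1-\eta)|z|/w\le\eta$. Each coordinate of $E$ equals one on exactly half of $\mathbb F$. The symmetric matrix of $\kappa$ on the line therefore has all row sums exactly equal to $M\bar\kappa$. This is at most $\lambda_0$, with equality for a minimal line. The diagonal entries are one, and the other entries are within $\eta/4$ of $\bar\kappa$. On the orthogonal complement of the constant vector, the eigenvalues are thus at most $2+\eta M/4\le\lambda_0$. This proves (A.2) for subsets of a line, and the equality statement.

For a general nonempty $V$, join two points if their difference is short. Let $s=|V|$, let $B$ be a largest intersection of $V$ with a line, and put $b=|B|$.

Suppose $b\le s/2$. By (F3), adjacent points have at most $b-2$ common neighbors, so their degrees sum to at most $s+b-2$. Summing over edges and applying the Cauchy–Schwarz inequality, the average degree is at most $3s/4-1$. A point thus has on average at least $s/4$ non-neighbors other than itself. The left side of (A.2) is then at most $s(1+2\eta s-8\eta s/4)=s$.

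Suppose $b>s/2$, and put $t=s-b\le b-1$. By (F2) and (F3), each point of $V\setminus B$ has at most one neighbor in $B$. The left side of (A.2) is at most
$$\lambda_0b+2t\{2\eta-8\eta(b-1)\}+t(1+2\eta t)\le\lambda_0b+(1+4\eta)t\le\lambda_0s.\qquad∎$$

**Lemma 5 (Disjoint lines in a random set).** *Let $W$ contain each point of $\mathcal X$ independently with probability $p$. With probability at least $1/2$, $W$ contains $k'\equiv\lceil p|\mathcal X|/(128M)\rceil$ disjoint minimal lines.*

*Proof.* In this proof all lines are minimal. Call $V$ $(Q,\xi)$-regular if each of its points lies on between $(1-\xi)Q$ and $(1+\xi)Q$ lines contained in $V$.

Given $x\in W$, the number of lines through $x$ contained in $W$ is binomial by (F2), with a common mean $Q_0\ge2^wp^M$. Put $\xi_0=3^{-M}/10$. The choice of $M$ gives
$$2^{-M}Q_0\xi_0^2\ge2^{w/2}/100,\qquad\text{whereas}\qquad\ln|\mathcal X|\le N\ln M.\tag{A.3}$$
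By Chernoff's bound, with probability at least $1/2$, $W$ is $(Q_0,\xi_0)$-regular and $|W|\ge p|\mathcal X|/2$. Fix such a $W$.

Suppose that $V\subset W$ is $(Q,\xi)$-regular, where $|V|\ge|W|/2$, $Q\ge2^{-M}Q_0$ and $\xi_0\le\xi\le1/10$. Select each line in $V$ independently with probability $\pi=1/(8MQ)$. Let $V'$ consist of the points of $V$ on no selected line.

For $x\in V$, let $Y_x$ count the lines through $x$ in $V$ that meet no selected line avoiding $x$. If $x\in V'$, then $Y_x$ is the number of lines through $x$ in $V'$. By (F3), a line avoiding $x$ meets at most one line through $x$. Hence $Y_x$ is a sum of independent indicators. Each has mean $(1-\pi)^\nu$ for some $\nu$ with $|\nu-(M-1)Q|\le2M\xi Q$.

Put $Q'=Q(1-\pi)^{(M-1)Q}\ge7Q/8$. Then $\mathbb EY_x\in(1\pm2\xi)Q'$, and Hoeffding's inequality gives
$$\mathbb P\big[|Y_x-Q'|>3\xi Q'\big]\le2\exp(-\xi^2Q/2).$$
By (A.3), $V'$ is $(Q',3\xi)$-regular with probability at least $0.9$.

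The expected number of selected lines is $\mu\in(1\pm\xi)|V|/(8M^2)$, which is large. The actual number lies in $[0.9\mu,2\mu]$ with probability at least $0.9$. The expected number of selected lines that meet another selected line is at most $1.1MQ\pi\mu\le\mu/7$. So there are at most $\mu/2$ such lines with probability at least $5/7$.

Fix an outcome with all three properties. It yields at least $|V|/(32M^2)$ disjoint lines in $V\setminus V'$, and $|V'|\ge(1-1/(2M))|V|$. Starting from $W$, the hypotheses on $(V,Q,\xi)$ remain valid for $M$ successive rounds. Together these rounds yield at least $|W|/(64M)$ disjoint lines. ∎

### A.2 Proof of Theorem 1

The target rate is $r^2\varepsilon$. Let $\theta_*$ minimize $S$ over $\Theta(A)$. Applying (A.1) to the union of $A$ and an optimal $k$-point codebook gives
$$S(\theta_*)\le S_k^*+\lambda|A|\le S_k^*+Cr^2\varepsilon.\tag{A.4}$$

**Step 1: scales.** Put $t_j=12\cdot2^jr$ and $J_0=\lfloor d^{-1}\log_2k\rfloor$. For the anchored estimator, let $J=\min\{J_0,\lceil d^{-1}\log_2(1/\varepsilon)\rceil\}$. For the ordinary estimator with $d\ge3$, let $J=J_0$. In both cases,
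$$\rho(\cdot,\theta)\le t_J^2\ \text{ for all }\theta\in\Theta(A),\qquad H\equiv\sum_{j=0}^J2^{j(2-d)}\le\min\{2k,4/\varepsilon\}.\tag{A.5}$$
For the first claim, $t_J\ge6$ if $J=J_0$. Otherwise $\varepsilon k\ge1$, and $A$ is a net of radius at most $6r\varepsilon^{-1/d}\le t_J$. For the second, use $H\le2^{J+1}$ in the anchored case and $H\le2$ when $d\ge3$.

For $0\le j\le J$, (2.1) gives a partition $\Pi_j$ of $\mathbb B$ into at most $k2^{-jd}$ cells of diameter at most $t_j$. When $d=1$, take instead the nested partitions of $[-1,1]$ into $2^{J_0-j}$ equal intervals. Their lengths lie between $t_j/6$ and $t_j$.

Call $I\in\Pi_j$ *light* if $P(I)\le24\cdot4^{-j}/k$. Let $j(x)$ be the largest $j\le J$ for which the cell of $x$ in $\Pi_j$ is light, with $j(x)=0$ if there is none. The sets $R_j=\{x:j(x)=j\}$ are nonrandom, and
$$P(R_j)\le24\cdot2^{-j(d+2)}.\tag{A.6}$$
Define the truncated loss and its empirical process by
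$$g_\theta(x)=\min\{\rho(x,\theta),36t_{j(x)}^2\},\qquad Z=\sup_{\|\theta\|_0\le k}|(P_n-P)g_\theta|.$$

**Step 2: localization.** Suppose that $\theta\in\Theta(A)$ and $\rho(x,\theta)>g_\theta(x)$. Let $j$ be the largest integer with $\rho(x,\theta)>9t_j^2$. Then $j(x)<j\le J$ and $\rho(x,\theta)\le36t_j^2$. The cell $I\in\Pi_j$ containing $x$ is not light, so
$$P(I)>24\cdot4^{-j}/k=2\lambda/(3t_j^2).$$
For $\theta=\theta_*$ this contradicts Lemma 1, and hence $g_{\theta_*}=\rho(\cdot,\theta_*)$. For $\theta=\widehat\theta$, Lemma 1 gives $P_n(I)\le P(I)/2$.

Let $U_j$ be the union of the cells $I\in\Pi_j$ with $P_n(I)\le P(I)/2$. Since $P_ng_{\widehat\theta}\le S_n(\widehat\theta)\le S_n(\theta_*)=P_ng_{\theta_*}$, we obtain
$$S(\widehat\theta)-S(\theta_*)\le2Z+36\sum_{j=0}^Jt_j^2P(U_j).\tag{A.7}$$

For a fixed set $U$, Chernoff's bound gives $\mathbb P[P_n(U)\le P(U)/2]\le e^{-nP(U)/8}$. Take a union bound over $j$ and over the $2^{|\Pi_j|}$ unions of cells. With probability at least $1-e^{-y}/2$, for all $j\le J$,
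$$P(U_j)\le\frac{8(|\Pi_j|+y+J-j+2)}{n}\le\frac{32y\,k2^{-jd}}{n},$$
where we used $k2^{-jd}\ge J-j+1$. On this event, (A.5) bounds the last term of (A.7) by
$$Cyr^2Hk/n\le Cyr^2\varepsilon.\tag{A.8}$$

**Step 3: the mean of $Z$.** First let $d\ge2$. For $u>0$, there is a $3ru$-net with at most $\max\{1,ku^{-d}\}$ points. It has at most $(1+eu^{-d})^k$ nonempty subsets of size at most $k$. Rounding a codebook to this net changes $g_\theta$ on $R_j$ by at most $36t_jru$.

Apply symmetrization and Dudley's entropy bound to the functions $g_\theta1_{R_j}$. Their $L_2(P_n)$ distances are at most $\sqrt{P_n(R_j)}$ times their supremum distances. Therefore
$$\mathbb E\sup_\theta|(P_n-P)g_\theta1_{R_j}|\le C\sqrt{\frac{P(R_j)}n}\left(t_j^2+t_jr\sqrt k\int_0^{12\cdot2^j}\sqrt{\ln(1+eu^{-d})}\,du\right).$$
Because $d\ge2$, the integral is at most $C(\sqrt d+j)$, and $t_j\le12r\sqrt k$. By (A.6), the right side is at most $Cr^2\sqrt{k/n}\,2^{-jd/2}(\sqrt d+j)$. Summing over $j$ gives
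$$\mathbb EZ\le Cr^2\varepsilon.\tag{A.9}$$

Now let $d=1$. Since the partitions are nested, $R_j$ is a union of intervals $I\in\Pi_j$. On such an interval, $g_\theta$ is bounded by $36t_j^2$ and is $12t_j$-Lipschitz. If $g_0$ denotes its limit at the left endpoint, then
$$(P_n-P)(g_\theta1_I)=g_0\,(P_n-P)(I)+\int_Ig_\theta'(u)\,(P_n-P)\big(I\cap(u,\infty)\big)\,du.$$
The expected supremum of the absolute value is thus at most $48t_j^2\sqrt{P(I)/n}$. By the Cauchy–Schwarz inequality, the intervals of $R_0$ contribute at most $Cr^2\sqrt{k/n}$ in total. An interval of $R_j$ with $j\ge1$ is light and contributes at most $Ct_jr/\sqrt{kn}$. These intervals are disjoint across all $j$, so their values $t_j$ sum to at most $12$. Since $r=1/k$, (A.9) follows again.

**Step 4: concentration.** By (A.5) and (A.6),
$$Pg_\theta^2\le Cr^4H\le Cr^4k,\qquad g_\theta\le36t_J^2\le Cr^2Hk\le Cr^2k/\varepsilon.$$
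Lemma 2 and (A.9) give $Z\le Cyr^2\varepsilon$ with probability at least $1-e^{-y}/2$. Combining this with (A.4), (A.7) and (A.8) proves (3.1). ∎

### A.3 Proof of Theorem 2

Theorem 1 of Bartlett, Linder and Lugosi (1998) gives the left side of (1.2) for all $d$, all $k\ge3$ and all $n\ge Ck$. Since $\mathcal R$ is nonincreasing in $n$, the lower bound in (3.2) follows. This proves (3.3) when $D$ is below any given universal constant.

We may therefore assume that $D$ is large. Choose the largest $N$ in Lemma 3 with $C_1N\ln N\le D$, where $C_1$ is a sufficiently large universal constant. Then $M\ge cD/\ln D$.

**Step 1: the atoms.** With $k'$ as in Lemma 5, put
$$L=\lceil8|\mathcal X|/k'\rceil,\qquad K=|\mathcal X|+Lk'.$$
Then $M\le L\le CM$ and $9|\mathcal X|\le K\le10|\mathcal X|$. The choice of $N$ ensures that $K\le k$ and $d_1+L+1\le d$. Set
$$T=\lceil k/K\rceil,\qquad k_0=T|\mathcal X|,\qquad k_1=k-k_0.$$
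Since $TK/2\le k\le TK$, we have $2k_0\le k_1\le TLk'$.

Let $e_0,\dots,e_L$ be orthonormal vectors in $\mathbb R^d$, orthogonal to the range of $\phi$. For each *site* $(\tau,x)\in\{1,\dots,T\}\times\mathcal X$, create the following atoms:

- a *hub* of weight $M$ at $a_\tau+\phi(x)+e_0/\sqrt M$;
- for each $i\in\{1,\dots,L\}$, a *satellite* of weight one at $a_\tau+\phi(x)+e_i$.

Choose the translations $a_\tau\in\mathbb R^d$ so that atoms with different $\tau$ are at distance at least $2$. By a volume argument, this can be done with all atoms in a ball of radius $CT^{1/d}\le Ck^{1/d}$. We rescale to $\mathbb B$ at the end, and until then codebooks may lie anywhere in $\mathbb R^d$.

There are $k_0$ hubs and $N_s\equiv Lk_0$ satellites. The satellites with a given pair $(\tau,i)$ form a *layer*, which is a copy of $\mathcal X$.

**Step 2: the $\ell_0$-penalized problem.** Write $\omega_\alpha$ for the weight of an atom $\alpha$. For a nonempty set $V$ of atoms, let $\omega(V)$ be its total weight and
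$$\operatorname{cost}(V)=\min_{z\in\mathbb R^d}\sum_{\alpha\in V}\omega_\alpha\|\alpha-z\|^2.$$
We claim that, if $V$ has $s$ satellites and $h$ hubs, then
$$\operatorname{cost}(V)+\lambda_0\ge s+\lambda_0h.\tag{A.10}$$

Put $\kappa(\alpha,\beta)=\frac12(\omega_\alpha^{-1}+\omega_\beta^{-1}-\|\alpha-\beta\|^2)$. Within a layer, this is the function of Lemma 4. For distinct atoms at the same site, it is zero. For all other pairs of distinct atoms, it is at most $-1/2$. Expressing a variance through pairwise distances gives
$$\operatorname{cost}(V)=s+h-1-\frac{\Gamma}{\omega(V)},\qquad\Gamma\equiv\sum_{\alpha\ne\beta}\omega_\alpha\omega_\beta\,\kappa(\alpha,\beta),$$
where the sum runs over ordered pairs in $V$. Thus (A.10) is equivalent to
$$\Gamma\le(\lambda_0-1)(1-h)(s+Mh).$$
By (A.2), a layer containing $s'$ points of $V$ contributes at most $(\lambda_0-1)s'$ to $\Gamma$. We use this and $M\ge2\lambda_0$ in three cases.

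- If $h=0$, summing over layers gives $\Gamma\le(\lambda_0-1)s$.
- If $h=1$, let $f$ be the number of satellites in $V$ that are not at the hub's site. A layer with none of them has at most one point of $V$ and contributes nothing. The other layers contain at most $2f$ points of $V$. Hence $\Gamma\le2(\lambda_0-1)f-Mf\le0$.
- If $h\ge2$, each satellite is at a different site from at least $h-1$ hubs. Hence
$$\Gamma\le(\lambda_0-1)s-Ms(h-1)-\tfrac12M^2h(h-1)\le-(\lambda_0-1)(h-1)(s+Mh).$$

This proves (A.10). Equality holds for a minimal line in a layer, and for a hub together with any set of its own satellites.

Let $F(\theta)=\sum_\alpha\omega_\alpha\rho(\alpha,\theta)$. Sum (A.10) over the nonempty Voronoi cells of $\theta$, first for all atoms and then for an arbitrary set $U$ of satellites. This gives
$$F(\theta)+\lambda_0\|\theta\|_0\ge N_s+\lambda_0k_0,\qquad\sum_{\alpha\in U}\rho(\alpha,\theta)+\lambda_0\|\theta\|_0\ge|U|.\tag{A.11}$$

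**Step 3: many dissimilar solutions.** Call $U$ *admissible* if it is a union of $k_1$ disjoint minimal lines, each within a layer. Every admissible set has size $u\equiv k_1M$, and $cN_s\le u\le N_s$.

Draw the random set of Lemma 5 independently in each of the $TL$ layers, and condition on the conclusion of that lemma holding in all of them. Since $k_1\le TLk'$, the union of these sets contains an admissible set $U$. Conditioning multiplies probabilities by at most $2^{TL}$. Also $TL=N_s/|\mathcal X|\le\eta u/8$, because $|\mathcal X|$ is large. For any fixed admissible $U'$, the binomial tail bound gives
$$\mathbb P\big[|U\cap U'|>\eta u/4\big]\le2^{TL}(4ep/\eta)^{\eta u/4}\le e^{-\eta u/8}.$$
Let $\mathcal U$ be a maximal family of admissible sets whose pairwise intersections have size at most $\eta u/4$. Every admissible set meets some member of $\mathcal U$ in more than $\eta u/4$ points, so
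$$\ln|\mathcal U|\ge\eta u/8.\tag{A.12}$$

**Step 4: reduction to testing.** Let $\zeta^2=\min\{1,\eta N_s/(64n)\}$. For $U\in\mathcal U$, raise the weight of each satellite in $U$ to $1+\zeta$. The total weight $\Omega$ does not depend on $U$ and lies in $[N_s,3N_s]$. Let $P_U$ be the normalized distribution. Its risk function is $F_U/\Omega$, where
$$F_U(\theta)=F(\theta)+\zeta\sum_{\alpha\in U}\rho(\alpha,\theta).$$

Partition the atoms into the $k_1$ lines of $U$ and the remainders of the $k_0$ sites. Use the centroids of these sets, under the original weights, as code points. The equality cases of (A.10) give
$$F_U^*\equiv\min_{\|\theta\|_0\le k}F_U(\theta)\le N_s-\lambda_0k_1+\zeta(u-\lambda_0k_1).$$
For distinct $U,U'\in\mathcal U$ and $\|\theta\|_0\le k$, apply (A.11) to $U\cup U'$. Since $k_0\le k_1/2$ and $\lambda_0k_1=\eta u$,
$$[F_U(\theta)-F_U^*]+[F_{U'}(\theta)-F_{U'}^*]\ge\zeta\big\{\lambda_0(k_1-k_0)-|U\cap U'|\big\}\ge\zeta\eta u/4.$$
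Thus a codebook has excess risk below $\zeta\eta u/(8\Omega)$ for at most one member of $\mathcal U$.

The Kullback–Leibler divergence is bounded by the $\chi^2$ divergence, so
$$n\,\mathrm{KL}(P_U,P_{U'})\le2n\zeta^2u/\Omega\le\eta u/32.$$
By (A.12) and Fano's inequality, every test for $U$ errs with average probability at least $1/2$. Every estimator therefore has expected excess risk at least $\zeta\eta u/(16\Omega)\ge c\zeta$ under some $P_U$.

Rescaling the atoms into $\mathbb B$ multiplies risks by at least $ck^{-2/d}$. Finally, $N_s\ge k_1M\ge2kM/3$ and $M\ge cD/\ln D$. This proves (3.3). ∎

### A.4 Proofs of Corollaries 1 and 2

The lower bound in (3.2) was derived at the start of Section A.3. For $n\ge4kd$, the upper bound follows by integrating (3.1) over $y\ge1$. For $n<4kd$, the net (2.1) with $k$ points has risk at most $9k^{-2/d}$. This proves Corollary 1.

Part (i) of Corollary 2 combines (3.2) and (3.3) with $D=d$. In part (ii), $D=\ln k$ and $k^{-2/d}\ge e^{-2}$, so the claim follows from (3.3). ∎
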